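\documentclass[a4paper,12pt]{article}
\usepackage{amsfonts,amsmath,amsthm,amssymb}
\usepackage[margin=0.9in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}{Definition}[section]
\newtheorem{question}{Question}[section]

\newcommand{\cO}{\mathcal{O}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\ol}{\overline}
\newcommand{\wot}{\mathbin{\widehat{\otimes}}}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Aut}{Aut}
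\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\ad}{ad}

\begin{document}

\title{A Rigidity Theorem for the skew fields\\ of Iwasawa algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent Let $G$ be a $p$-valuable group, and let $Q$ be the skew field of fractions of its Iwasawa algebra, in characteristic $0$ or $p$. We prove that $Q$ determines the Iwasawa algebra up to conjugation. If $G$ is semisimple, then $Q$ determines $G$ itself and has finite outer automorphism group. As an application, the Linnell skew fields of the principal congruence subgroups of $SL_n(\Z)$, for $n\geq 3$ and levels $N\geq 3$ with $N\not\equiv 2 \pmod 4$, are pairwise non-isomorphic.
\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Background}

Let $p$ be a prime. Our coefficient ring $\cO$ is either the ring of integers of a finite extension $K$ of $\Q_p$, with uniformiser $\pi$ and residue field $k$, or a finite field $k$ of characteristic $p$. In the second case we put $K=k$ and $\pi=0$. The letters $G$ and $H$ denote non-trivial \emph{$p$-valuable} groups, that is, complete $p$-valued groups of finite rank in the sense of \cite{Lazard}. Every closed subgroup of a uniform pro-$p$ group is $p$-valuable. We write $\g$ for the $\Q_p$-Lie algebra of $G$.

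The \emph{Iwasawa algebra}
\[
\cO G:=\varprojlim_{U\trianglelefteq_o G}\cO[G/U]
\]
is a Noetherian domain, so it has a skew field of fractions $Q(\cO G)$. This is also the skew field of fractions of $KG:=\cO G\otimes_\cO K$.

The ring theory of $\cO G$ has been modelled on that of enveloping algebras and polycyclic group algebras \cite{survey}. In both of those subjects, the structure theory has two parts: one describes the prime ideals $P$, and one describes the quotient rings of the factors modulo $P$.

For Iwasawa algebras, attention has gone to the first part. Ardakov \cite{nilpotent} proved that faithful primes of nilpotent Iwasawa algebras in characteristic $p$ are controlled by the centre. Jones \cite{Jones1} brought these methods to characteristic $0$, and showed that faithful primitive ideals of $KG$ are controlled by $C_G(Z_2(G))$ when $G$ is nilpotent. Later work includes \cite{Jones2,JW} for nilpotent groups and \cite{Mann} for simple groups. The proofs in \cite{nilpotent,Jones1} take place inside the quotient ring $Q(\cO G/P)$, with the help of a valuation. Yet little is known about these quotient rings, even when $P=0$. The main result we know of is the computation of the centre in certain cases \cite{centres}.

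\begin{question}\label{question}
How much of $\cO G$, and how much of $G$, can be recovered from the skew field $Q(\cO G)$?
\end{question}

The two classical models suggest opposite answers. Gelfand and Kirillov \cite{GK} proved that the enveloping algebra of a nilpotent Lie algebra in characteristic $0$, or of $\mathfrak{sl}_n$, has a Weyl skew field as its quotient ring. Such a skew field remembers only two integers. (For other simple Lie algebras see \cite{Premet}.) On the other hand, Farkas, Schofield, Snider and Stafford \cite{FSSS} proved that a finitely generated torsion-free nilpotent group is determined by the skew field of its group algebra; see \cite{LW} for a recent extension. We will show that Iwasawa algebras are rigid, and that for them rigidity is not confined to nilpotent groups.

\subsection{Main Results}

Our main theorem answers the first half of Question \ref{question} for all $G$. No continuity is assumed in it.

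\begin{theorem}\label{A}
Let $G$ and $H$ be $p$-valuable groups, and let $\theta:Q(\cO G)\to Q(\cO H)$ be an isomorphism of $\cO$-algebras. Then
\[
\theta(\cO G)=u\,(\cO H)\,u^{-1}\qquad\text{for some }u\in Q(\cO H)^\times .
\]
If $\cO$ is $\Z_p$ or $\F_p$, this applies to every isomorphism of rings.
\end{theorem}

In particular, $KG\cong KH$ implies $\cO G\cong\cO H$ as $\cO$-algebras. To recover the group, we impose the condition
\begin{equation}\tag{$*$}\label{star}
\ad(x)\text{ has rank at least $2$ for every non-zero }x\in\g .
\end{equation}

\begin{theorem}\label{B}
Suppose that $G$ satisfies \eqref{star}, let $H$ be any $p$-valuable group, and let $\theta:Q(\cO G)\to Q(\cO H)$ be an isomorphism of $\cO$-algebras.
\begin{itemize}
\item[(i)] There exist an isomorphism $\varphi:G\to H$, a continuous character $\chi:G\to\cO^\times$ and $u\in Q(\cO H)^\times$ such that
\[
\theta(g)=\chi(g)\,u\varphi(g)u^{-1}\qquad\text{for all }g\in G.
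\]
\item[(ii)] If $\g$ is semisimple, then $Q(\cO G)$ has centre $K$, and its group of $\cO$-algebra automorphisms modulo inner automorphisms is the finite group $\Hom(G,\cO^\times)\rtimes\Out(G)$.
\end{itemize}
\end{theorem}

\noindent\textbf{Examples:} 1. Every semisimple $\g$ satisfies \eqref{star}, because the Killing form shows that $\ad(x)$ has even rank. Automorphisms of $\g$ have determinant $\pm1$, so $G$ is not isomorphic to a proper open subgroup $U$. Hence $Q(\cO G)\not\cong Q(\cO U)$, although the first has finite dimension over the second.\\

\noindent 2. Condition \eqref{star} also holds when $\g=\Q_p^n\rtimes\mathfrak{sl}_n(\Q_p)$ with $n\geq2$. It holds for the solvable groups $\cO_F\rtimes(1+p^2\cO_F)$, where $F\neq\Q_p$ is a finite extension of $\Q_p$.\\

\noindent 3. If $G$ is abelian, then $\cO G$ is a power series ring, and most of its automorphisms do not come from $G$. So Theorem \ref{B}(i) needs some hypothesis on $G$.\\

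Nilpotent groups never satisfy \eqref{star}, and we do not prove that they are determined by their skew fields. We do recover the Lie algebra, in contrast with the theorem of Gelfand and Kirillov.

\begin{corollary}\label{C}
Suppose that $K$ has characteristic $0$, and that $G$ and $H$ are nilpotent, with Lie algebras $\g$ and $\mathfrak{h}$. If $Q(\cO G)\cong Q(\cO H)$ as $\cO$-algebras, then $\g\otimes K\cong\mathfrak{h}\otimes K$.
\end{corollary}

The method also applies to discrete groups. Let $\Gamma_n(N)$ be the kernel of $SL_n(\Z)\to SL_n(\Z/N)$. For a group $\Gamma$, let $\cD(\Gamma)$ be the division closure of $\Q\Gamma$ in the algebra of operators affiliated to the von Neumann algebra of $\Gamma$. For the groups below this is a skew field \cite{FL}, called the \emph{Linnell skew field}. The next theorem is an algebraic counterpart of Connes' rigidity problem for these lattices.

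\begin{theorem}\label{D}
Let $n,m\geq3$, and let $N,N'\geq3$ be integers not congruent to $2$ modulo $4$. If the rings $\cD(\Gamma_n(N))$ and $\cD(\Gamma_m(N'))$ are isomorphic, then $n=m$ and $N=N'$.
\end{theorem}

All of these results rest on the following statement, which turns a map of skew fields into a finitely generated bimodule.

\begin{theorem}\label{E}
Every ring homomorphism $\theta:\cO G\to Q(\cO H)$ is continuous for the Lazard valuation on $Q(\cO H)$. Moreover, there is a non-zero finitely generated right $\cO H$-submodule $L$ of $Q(\cO H)$ such that $\theta(\cO G)L=L$.
\end{theorem}

Theorem \ref{E} is proved in section 3. We attach to each element of the skew field a height, which measures the size of its denominator. Baire's theorem bounds this height on $\theta(\cO G)$, and a fixed point theorem produces $L$. In section 4 we show that the resulting bimodule can be taken to be free, which gives Theorem \ref{A}. Section 5 contains the proofs of Theorem \ref{B} and Corollary \ref{C}, and section 6 the proof of Theorem \ref{D}.

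Several ingredients adapt known ideas. The divisibility argument for continuity is classical for Henselian fields \cite{Schmidt}. The fixed point theorem is a version of the theorem of Schlichting and Bergman--Lenstra \cite{Schlichting,BL}, and we follow the proof of Wagner \cite{Wagner}. Counting in codimension one is used in a similar way to regularise birational actions in \cite{CC,LU}. The freeness argument is modelled on \cite{AG,Jothilingam}. The passage from twisted coproducts to Galois algebras is as in \cite{Davydov,EG}. The ring-theoretic step behind Theorem \ref{B} is an analogue of the rigidity of $p$-adic group rings of finite $p$-groups \cite{RS,Weiss}.

\section{Preliminaries}

In this section $\Lambda$ is the Iwasawa algebra of a $p$-valuable group $G$, and $Q$ is its skew field of fractions. Since $\Lambda\cong\Lambda^{op}$, each statement has a mirror image, which we use without comment.

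\subsection{Valuations and dimension}

After a suitable choice of $p$-valuation and a rescaling, $\Lambda$ carries a complete valuation $v:\Lambda\to\mathbb{N}\cup\{\infty\}$ with
\[
\gr\Lambda=k[X_1,\dots,X_D].
\]
Here the $X_i$ are commuting variables of positive degree, $D=\dim G+1$ in characteristic $0$, and $D=\dim G$ in characteristic $p$. See \cite[III.2.3.3]{Lazard}, \cite[\S7]{CSS} and \cite[\S6]{nilpotent}. We call $v$ the \emph{Lazard valuation}. It extends to $Q$, and makes $Q$ a Hausdorff topological skew field. Each $x\in Q^\times$ has a symbol $\gr x\in k(X_1,\dots,X_D)$, and $\gr(xy)=\gr x\cdot\gr y$.

We will use the following standard consequences; see \cite{LVO} and \cite[\S5]{survey}.

\begin{itemize}
\item[(P1)] $\Lambda$ is a compact local ring with residue field $k$, and $v$ defines the $\m$-adic topology, where $\m=\m_\Lambda$ is the maximal ideal. Every finitely generated module has a finite free resolution.
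\item[(P2)] For a non-zero finitely generated module $X$, let $d(X)$ be the Krull dimension of $\gr X$ for a good filtration, and put $d(0)=-\infty$. Then $\log|X/\m^nX|$ has order of growth $n^{d(X)}$. The dimension of an extension is the larger of the dimensions of its two terms, and $d(X)<D$ if and only if $X$ is torsion.
\item[(P3)] $\Ext^i_\Lambda(X,\Lambda)=0$ for $i<D-d(X)$, and $d(\Ext^i_\Lambda(X,\Lambda))\leq D-i$ for all $i$.
\end{itemize}

By (P1) and (P3), the groups $\Ext^i_\Lambda(X,Y)$ are finite whenever $X$ is finite and $Y$ is finitely generated.

\begin{lemma}\label{order}
Let $L$ be a non-zero finitely generated left or right $\Lambda$-submodule of $Q$.
\begin{itemize}
\item[(i)] If $x\in Q^\times$ satisfies $xL\subseteq L$ or $Lx\subseteq L$, then $\gr x\in\gr\Lambda$.
\item[(ii)] If $\Lambda\subseteq C\subseteq Q$ is a ring with $CL\subseteq L$ or $LC\subseteq L$, then $C=\Lambda$.
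\end{itemize}
\end{lemma}

\begin{proof}
Choose $0\neq b\in\Lambda$ with $bL\subseteq\Lambda$ or $Lb\subseteq\Lambda$. The symbols of the elements of $L$ span a non-zero $\gr\Lambda$-submodule of $(\gr b)^{-1}\gr\Lambda$, and this is stable under $\gr x$. So $\gr x$ is integral over the polynomial ring $\gr\Lambda$, which proves (i).

By (i), we can raise the value of any non-zero $x\in C$ by subtracting an element of $\Lambda$. Repeating this, and using the completeness of $\Lambda$, gives $x\in\Lambda$.
\end{proof}

\begin{lemma}\label{symmetry}
Let $A$ and $B$ be Iwasawa algebras of $p$-valuable groups, and let $X$ be an $A$-$B$-bimodule which is finitely generated on both sides. Then $X$ has the same dimension over $A$ as over $B$.
\end{lemma}

\begin{proof}
The $A$-module $X/X\m_B$ is finite, so it is killed by some power $\m_A^c$. Hence $\m_A^{cn}X\subseteq X\m_B^n$ for all $n$. The same holds with the sides exchanged, and (P2) gives the result.
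\end{proof}

\subsection{Lattices and heights}

Let $T$ be a finitely generated torsion right $\Lambda$-module, with a good filtration $F_\bullet T$. Define
\[
e(T):=\sum_f\deg(f)\cdot\operatorname{length}\,(\gr T)_{(f)}\in\mathbb{N},
\]
where $f$ runs over the irreducible homogeneous elements of $\gr\Lambda$ up to scalars. Up to a constant factor depending only on $v$, this is the limit of $n^{1-D}\log|T/F_nT|$. So $e(T)$ does not depend on the filtration, and it is additive in short exact sequences. Also, $e(T)=0$ if and only if $d(T)\leq D-2$, and $e(\Lambda/b\Lambda)=v(b)$ for $0\neq b\in\Lambda$.

\begin{definition}
A \emph{lattice} is a non-zero finitely generated right $\Lambda$-submodule of $Q$. For lattices $L,L'$ and for $x\in Q$, put
\[
\delta(L,L'):=e\big((L+L')/L\big)=e\big(L'/(L\cap L')\big),\qquad
\hgt(x):=e\big((\Lambda+x\Lambda)/\Lambda\big).
\]
We call $\hgt(x)$ the \emph{height} of $x$.
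\end{definition}

By the Ore condition, the intersection of two lattices is a lattice, and all the modules in this definition are torsion. Additivity of $e$ gives $\delta(L,L'')\leq\delta(L,L')+\delta(L',L'')$, and clearly $\delta(xL,xL')=\delta(L,L')$ for $x\in Q^\times$. For $x,y\in Q$ and $a,b\in\Lambda$ with $b\neq0$, we have
\begin{equation}\label{height}
\hgt(x\pm y)\leq\hgt(x)+\hgt(y),\qquad \hgt(xy)\leq\hgt(x)+\hgt(y),\qquad \hgt(ab^{-1})\leq v(b).
\end{equation}
The last inequality holds because $(\Lambda+ab^{-1}\Lambda)/\Lambda$ is a quotient of $\Lambda/b\Lambda$.

Put $\deg L:=\delta(\Lambda,L)-\delta(L,\Lambda)$. Then $\deg L-\deg L'=e(L/L')$ whenever $L'\subseteq L$. It follows that $\deg(xL)-\deg L$ is independent of $L$, so it defines a homomorphism $Q^\times\to\Z$.

\begin{lemma}\label{hull}
For each lattice $L$, there is a largest lattice $\ol L$ which contains $L$ and has the same degree.
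\end{lemma}

\begin{proof}
Choose $b\neq0$ with $L\subseteq b^{-1}\Lambda$, and let $L'\supseteq L$ have the same degree as $L$. The module $T=(b^{-1}\Lambda+L')/b^{-1}\Lambda$ is a quotient of $L'/L$, so $\Ext^1_\Lambda(T,\Lambda)=0$ by (P3). Thus the torsion module $T$ embeds in $b^{-1}\Lambda+L'$, and so $T=0$.

Hence every such $L'$ lies in the Noetherian module $b^{-1}\Lambda$. The sum of two of them again has the same degree as $L$, so there is a largest one.
\end{proof}

Note that $L'\subseteq\ol L$ if and only if $\delta(L,L')=0$. Therefore $L'\subseteq\ol L$ implies $\ol{L'}\subseteq\ol L$, with equality if $\deg L'=\deg L$. Also $\ol{xL}=x\ol L$ for $x\in Q^\times$.

\section{Using compactness}

Throughout this section, $\Lambda=\cO H$ and $Q=Q(\cO H)$.

\subsection{A fixed point theorem}

\begin{proposition}\label{fixed}
Let $\Gamma$ be a subgroup of $Q^\times$ on which the height is bounded. Then $\Gamma$ stabilises a lattice.
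\end{proposition}

\begin{proof}
Let $\mathcal{L}=\{g\Lambda:g\in\Gamma\}$. Then $\delta$ is bounded on $\mathcal{L}\times\mathcal{L}$. The homomorphism $g\mapsto\deg(g\Lambda)$ is bounded, hence zero, so $\Gamma$ preserves degrees.

For a non-empty finite sum $S$ of members of $\mathcal{L}$, put $m(S)=\max\{\delta(S,L):L\in\mathcal{L}\}$. This is finite, and it can only decrease when $S$ is enlarged. Let $m$ be its least value, and call $S$ \emph{good} if $m(S)=m$. For good $S$, define
\[
N(S):=\sum_{L\in\mathcal{L},\ \delta(S,L)=m}S\cap L .
\]
This is a lattice contained in $S$. Each summand has degree $-m$, so $\deg N(S)\geq-m$. We may therefore fix a good $S$ for which $\deg N(S)$ is minimal.

Let $S'\supseteq S$ be another finite sum of members of $\mathcal{L}$. It is also good. If $\delta(S',L)=m$, then $m\geq\delta(S,L)\geq\delta(S',L)=m$. So $S\cap L$ is one of the summands of $N(S)$, and it has the same degree as $S'\cap L$. Hence $N(S')\subseteq\ol{N(S)}$. By the choice of $S$, the lattices $N(S')$ and $N(S)$ have the same degree, and so $\ol{N(S')}=\ol{N(S)}$.

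For $g\in\Gamma$, the sum $gS$ is good and $N(gS)=gN(S)$ also has minimal degree. Taking $S'=S+gS$ gives $\ol{N(S)}=\ol{N(S')}=g\ol{N(S)}$.
\end{proof}

\subsection{Automatic continuity}

\begin{lemma}\label{continuity}
Let $A=\cO G$, and let $\theta:A\to Q$ be a ring homomorphism. Then $v(\theta(x))\geq n$ for all $n\geq1$ and all $x\in\m_A^n$. In particular, $\theta$ is continuous.
\end{lemma}

\begin{proof}
The group $1+\m_A$ is pro-$p$, so each of its elements is an $r$-th power for every $r$ prime to $p$. Let $x\in\m_A$. Then $\gr\theta(1+x)$ is an $r$-th power in $k(X_1,\dots,X_D)^\times$ for every such $r$. By unique factorisation it lies in $k^\times$, and taking $r=|k|-1$ shows that it equals $1$. Thus $v(\theta(x))\geq1$, and the statement for $\m_A^n$ follows.
\end{proof}

\noindent\emph{Proof of Theorem \ref{E}.} Put $A=\cO G$. Continuity is Lemma \ref{continuity}. For $r\in\mathbb{N}$, let
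\[
C_r:=\{ab^{-1}:a,b\in\Lambda,\ v(b)\leq r\}.
\]
This is a continuous image of a compact space, so it is closed in $Q$. The closed sets $\theta^{-1}(C_r)$ cover the compact space $A$. By Baire's theorem, one of them contains a coset $x_0+\m_A^s$.

By \eqref{height}, the height is at most $2r$ on $\theta(\m_A^s)$. Since $\m_A^s$ has finite index in $A$, the height is bounded on all of $\theta(A)$. Proposition \ref{fixed} now gives a lattice $L$ stable under $\theta(A^\times)$. The local ring $A$ is generated additively by its units, so $\theta(A)L=L$.\qed

\section{Recovering the algebra}

In this section, $A=\cO G$ and $B=\cO H$ are $\cO$-subalgebras of a single skew field $Q$, which is the skew field of fractions of each of them.

\subsection{Two-sided lattices}

\begin{definition}
An \emph{$(A,B)$-lattice} is a non-zero $A$-$B$-subbimodule $L$ of $Q$ which is finitely generated on both sides. We put $L^{-1}:=\{x\in Q:LxL\subseteq L\}$, and we call $L$ \emph{reflexive} if $(L^{-1})^{-1}=L$.
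\end{definition}

Let $L$ be an $(A,B)$-lattice. By Lemma \ref{order}(ii), we have $\{x:xL\subseteq L\}=A$ and $\{x:Lx\subseteq L\}=B$. So $\End_B(L)=A$, and
\[
L^{-1}=\{x:xL\subseteq B\}=\{x:Lx\subseteq A\}.
\]
Thus $L^{-1}$ is at once $\Hom_B(L,B)$ and $\Hom_A(L,A)$, and in particular it is a $(B,A)$-lattice. It follows that $(L^{-1})^{-1}$ is a reflexive $(A,B)$-lattice containing $L$. A reflexive $(A,B)$-lattice is a reflexive module on each side.

The aim of this section is the following result.

\begin{proposition}\label{principal}
Every reflexive $(A,B)$-lattice has the form $uB=Au$ for some $u\in Q^\times$.
\end{proposition}

Fix a reflexive $(A,B)$-lattice $M$. It suffices to show that $M=uB$ for some $u$, since then $A=\End_B(M)=uBu^{-1}$. By Lemma \ref{symmetry}, the rings $A$ and $B$ have the same dimension $D$. Put
\[
Y_q:=\Ext^q_B(M,B).
\]
This is a $B$-$A$-bimodule, which is finitely generated on the left and vanishes for large $q$.

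\begin{lemma}\label{finite}
Each $Y_q$ is finitely generated as a right $A$-module, and $d(Y_q)\leq D-q-2$ for $q\geq1$.
\end{lemma}

\begin{proof}
Let $P_\bullet$ be a finite free resolution of the left $A$-module $k$, and let $I^\bullet$ be an injective resolution of the right $B$-module $B$. Consider the double complex
\[
\Hom_B(M,I^\bullet)\otimes_AP_\bullet\;\cong\;\Hom_B(\Hom_A(P_\bullet,M),I^\bullet).
\]
One of its spectral sequences has the finite groups $\Ext^q_B(\Ext^i_A(k,M),B)$ on its second page. So the total complex has finite cohomology groups.

The other spectral sequence has the groups $\Tor_i^A(Y_q,k)$ on its second page. No differential leaves the term $Y_q\otimes_Ak$, and those arriving there come from subquotients of $\Tor_r^A(Y_{q+r-1},k)$ with $r\geq2$. Suppose that $Y_{q'}$ is finitely generated over $A$ for all $q'>q$. Then these groups are finite, and so $Y_q\otimes_Ak$ is finite.

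Now $Y_q$ is the inverse limit of the finite right $A$-modules $Y_q/\m_B^nY_q$. So it is finitely generated over $A$ by the topological Nakayama lemma. The first claim follows by descending induction on $q$.

Since $M$ is reflexive over $B$, dualising a presentation of $M^{-1}$ gives an exact sequence $0\to M\to B^a\to B^b\to T\to0$. So $Y_q\cong\Ext_B^{q+2}(T,B)$ for $q\geq1$, and the bound follows from (P3). By Lemma \ref{symmetry}, it holds on either side.
\end{proof}

We make $\Ext^i_B(M,M)$ a left $A$-module through the second variable. It is finitely generated, being a subquotient of some $M^r$.

\begin{lemma}\label{ext}
We have $d(\Ext^i_B(M,M))\leq D-i-2$ for all $i\geq1$, and $\Ext^1_B(M,M)=0$.
\end{lemma}

\begin{proof}
Since $M$ has a finite free resolution over $B$, there is a spectral sequence of left $A$-modules
\[
\Tor_j^B(M,Y_q)\Longrightarrow\Ext_B^{q-j}(M,M).
\]
Each term is an $A$-$A$-bimodule. Resolving $Y_q$ shows that it is finitely generated on the left. Resolving $M$ shows that, on the right, it is a subquotient of some $Y_q^r$. By Lemmas \ref{symmetry} and \ref{finite}, it has dimension at most $D-q-2$ on the left whenever $q\geq1$. Only terms with $q\geq i$ contribute to $\Ext^i$, which proves the bound.

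Put $E=\Ext^1_B(M,M)$, so that $d(E)\leq D-3$. A presentation $0\to\Omega\to B^r\to M\to0$ gives an exact sequence of left $A$-modules
\[
0\to A\to M^r\to\Hom_B(\Omega,M)\to E\to0 .
\]
By (P3), we have $\Ext^1_A(E,A)=\Ext^2_A(E,A)=0$. Since $M$ is reflexive over $A$, it embeds in a free module of finite rank with torsion-free cokernel, and so $\Ext^1_A(E,M)=0$. Therefore $\Ext^1_A(E,M^r/A)=0$, and the surjection $\Hom_B(\Omega,M)\to E$ splits. But $E$ is torsion, while $\Hom_B(\Omega,M)$ is a torsion-free left $A$-module. So $E=0$.
\end{proof}

\subsection{Characteristic $p$}

The next lemma uses the fact that $kH$ is a group algebra.

\begin{lemma}\label{hopf}
Let $R=kH$, and let $X$ be a non-zero finitely generated right $R$-module.
\begin{itemize}
\item[(i)] If $\Ext^1_R(X,X)=0$, then $X$ is free.
\item[(ii)] If $\fc$ is a non-zero right ideal of $R$, then $\Hom_R(\fc,X)\neq0$.
\end{itemize}
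\end{lemma}

\begin{proof}
For an open normal subgroup $U$ of $H$, put $X_U:=X\otimes_{kU}R$. This is isomorphic to $X\otimes_kk[H/U]$ with the diagonal action. Since $H/U$ is a $p$-group, $X_U$ is an iterated extension of copies of $X$, and so is the kernel of the natural surjection $X_U\to X$.

(i) The hypothesis implies that $X_U\to X$ splits. So the natural map
\[
\Tor_1^{kU}(X,k)=\Tor_1^R(X_U,k)\longrightarrow\Tor_1^R(X,k)
\]
is surjective for every $U$. Write $X=R^r/\Omega$. This map is then
\[
(\Omega\cap R^r\m_{kU})/\Omega\m_{kU}\longrightarrow(\Omega\cap R^r\m_R)/\Omega\m_R .
\]
The submodules $R^r\m_{kU}$ form a basis of neighbourhoods of $0$ in $R^r$, and $\Omega\m_R$ is open in $\Omega$. So the map is zero for small $U$. Hence $\Tor_1^R(X,k)=0$, and $X$ is free.

(ii) Choose an $R$-linear map $X\to k$ sending some $x\in X$ to $1$, and choose $U$ so that $\fc$ has non-zero image in $k[H/U]$. The composite
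\[
R\longrightarrow X\otimes_kk[H/U]\longrightarrow k[H/U],\qquad 1\longmapsto x\otimes1\longmapsto1
\]
is the natural projection. So $\Hom_R(\fc,X_U)\neq0$, and therefore $\Hom_R(\fc,X)\neq0$.
\end{proof}

\noindent\emph{Proof of Proposition \ref{principal} in characteristic $p$.} By Lemmas \ref{ext} and \ref{hopf}(i), $M$ is a free right $B$-module. It is contained in $Q$, so it has rank $1$.\qed

\subsection{Characteristic $0$}

The proof of Lemma \ref{hopf}(i) does not work over $\Z_p$, so we reduce modulo $\pi$.\\

\noindent\emph{Proof of Proposition \ref{principal} in characteristic $0$.} Put $A_0=A/\pi A=kG$, $R=B/\pi B=kH$ and $M_0=M/\pi M$. The rings $A_0$ and $R$ have dimension $D-1$.

We first describe $M_0$. On either side, $M$ embeds in a free module with torsion-free cokernel, so $M_0$ is torsion-free over $A_0$ and over $R$. Finite free resolutions of $M$ remain exact modulo $\pi$, so $M_0$ has rank $1$ on each side.

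Let $V=M_0\otimes_RQ(R)$. Non-zero elements of $A_0$ act injectively on this one-dimensional space, hence bijectively, so $V$ is a left $Q(A_0)$-space. Its subspace $Q(A_0)M_0$ is one-dimensional, so non-zero elements of $R$ act bijectively on it. Therefore $Q(A_0)M_0=V$. A choice of non-zero vector in $V$ now identifies $Q(A_0)$ with $Q(R)$, and identifies $M_0$ with an $(A_0,R)$-lattice.

By the characteristic $p$ case, $(M_0^{-1})^{-1}=wR=A_0w$ for some $w$. Identify $A_0$ with $R$ by conjugating by $w$. Then $M_0$ becomes isomorphic, as a bimodule, to the two-sided ideal $\fc=w^{-1}M_0$ of $R$, and
\begin{equation}\label{homc}
\Hom_R(\fc,\fc)=\Hom_R(\fc,R)=R .
\end{equation}
Here and below, $\Hom_R$ and $\Ext_R$ refer to right modules.

Put $Z=R/\fc$. We claim that $d(Z)\leq D-4$. By \eqref{homc}, and because $\Ext^1_B(M,M)=0$, there are injections of left $A$-modules
\[
\Hom_R(\fc,Z)\hookrightarrow\Ext^1_R(\fc,\fc)=\Ext^1_B(M,M_0)\hookrightarrow\Ext^2_B(M,M).
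\]
So $d(\Hom_R(\fc,Z))\leq D-4$ by Lemma \ref{ext}. Let $Z_0$ be the largest left submodule of $Z$ of dimension at most $D-4$. It is a subbimodule; put $Z'=Z/Z_0$. In the exact sequence
\[
\Hom_R(\fc,Z)\to\Hom_R(\fc,Z')\to\Ext^1_R(\fc,Z_0),
\]
the last term is a subquotient of some $Z_0^r$. So the middle term has dimension at most $D-4$. It also embeds in some $(Z')^r$, which has no non-zero left submodule of such small dimension. Hence $\Hom_R(\fc,Z')=0$, and $Z'=0$ by Lemma \ref{hopf}(ii). This proves the claim, on either side by Lemma \ref{symmetry}.

Applying (P3) to $R$, we obtain
\[
\Ext^1_B(M,R)=\Ext^1_R(\fc,R)=\Ext^2_R(Z,R)=0.
\]
The module $Y_1/\pi Y_1$ embeds in $\Ext^1_B(M,R)$, so $Y_1=0$ by Nakayama's lemma. It follows that
\[
M^{-1}/\pi M^{-1}\cong\Hom_B(M,R)=\Hom_R(\fc,R)=R .
\]
By Nakayama's lemma again, $M^{-1}=Bf$ for some $f\in Q^\times$. Therefore $M=f^{-1}B$.\qed\\

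\noindent\emph{Proof of Theorem \ref{A}.} Use $\theta$ to identify the two skew fields, and put $A=\cO G$ and $B=\cO H$. By Theorem \ref{E}, there is a non-zero $A$-$B$-subbimodule $L_1$ of $Q$ which is finitely generated over $B$. By the mirror image of Theorem \ref{E}, there is another, $L_2$, which is finitely generated over $A$.

Since $B$ is an Ore domain, $L=L_1\cap L_2$ is non-zero, and so it is an $(A,B)$-lattice. Applying Proposition \ref{principal} to $(L^{-1})^{-1}$ gives $A=uBu^{-1}$.

Finally, any ring isomorphism is continuous on $\cO G$ by Lemma \ref{continuity}. So it is $\cO$-linear if $\cO$ is $\Z_p$ or $\F_p$.\qed

\section{Recovering the group}

\subsection{The conjugation action}

For a profinite set $X$, let $k[[X]]$ be the dual of the space $C(X,k)$ of locally constant functions on $X$. All cohomology is continuous. Recall from \cite{Lazard,Serre} that $G$ is a Poincar\'e duality group of dimension $\dim G$, and that the cohomological dimension of a closed subgroup equals its dimension.

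\begin{lemma}\label{vanishing}
Let $X$ be a profinite $G$-set in which every stabiliser has codimension at least $2$. Then $H^0(G,k[[X]])=H^1(G,k[[X]])=0$.
\end{lemma}

\begin{proof}
Write $X$ as an inverse limit of finite $G$-sets, and apply Poincar\'e duality to each of them. This shows that $H^i(G,k[[X]])$ is dual to $H^{\dim G-i}(G,C(X,k))$.

Let $\xi$ be a class in the latter group, with $i\leq1$. By Shapiro's lemma, its restriction to an orbit $Gx$ lies in $H^{\dim G-i}(G_x,k)=0$. Cohomology commutes with direct limits, so $\xi$ vanishes on a $G$-stable clopen neighbourhood of $Gx$. By compactness, $X$ is a finite disjoint union of $G$-stable clopen sets on which $\xi$ vanishes. So $\xi=0$.
\end{proof}

The next statement extends the computation of the centre in \cite{centre} to degree $1$.

\begin{lemma}\label{adjoint}
Suppose that $G$ satisfies \eqref{star}, and let $G$ act by conjugation. Then the augmentation ideal $I_0$ of $kG$ satisfies $H^1(G,I_0)=0$. Also, for each $r\geq1$, the centraliser of the diagonal copy of $G$ in $\cO(G^r)$ is $\cO$.
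\end{lemma}

\begin{proof}
If $1\neq g\in G$, then $\log g\neq0$, and the Lie algebra of $C_G(g)$ lies in the kernel of $\ad(\log g)$. So every point of $G^r\setminus\{1\}$ has a stabiliser of codimension at least $2$.

Choose open normal subgroups $G=U_0\supseteq U_1\supseteq\cdots$ with trivial intersection, and let $X_j=U_j^r\setminus U_{j+1}^r$. The locally constant functions on $G^r$ vanishing at $1$ form the direct sum of the spaces $C(X_j,k)$. Dually,
\[
k[[G^r]]/k\cong\prod_jk[[X_j]].
\]
By Lemma \ref{vanishing}, this module has no cohomology in degrees $0$ and $1$. For $r=1$ it is isomorphic to $I_0$, which proves the first claim. The second follows for $\cO=k$, and then in general by successive approximation modulo powers of $\pi$.
\end{proof}

\subsection{Comparing coproducts}

Suppose that $R=\cO G=\cO H$ as $\cO$-algebras. The two topologies agree, since both are $\m$-adic. The augmentation of $\cO H$ restricts to a continuous character $\chi$ of $G$. After composing with the automorphism $g\mapsto\chi(g)^{-1}g$ of $\cO G$, we may assume that $G$ and $H$ define the same augmentation $\varepsilon:R\to\cO$.

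\begin{proposition}\label{groups}
In this situation, if $G$ satisfies \eqref{star}, then $u^{-1}Hu=G$ for some $u\in R^\times$.
\end{proposition}

\begin{proof}
Let $\Delta,\Delta':R\to R\wot R$ be the coproducts defined by $G$ and by $H$. We first show that they are conjugate.

Put $I=\ker\varepsilon$ and $T_n=(\m^nI)\wot I$. Since $\m I=I\m$, each $T_n$ is an ideal of $R\wot R$, and $T_0T_n+T_nT_0\subseteq T_{n+1}$. Let $G$ act by conjugation through $\Delta$. Since $I$ is topologically free over $\cO$,
\[
T_n/T_{n+1}\cong(\m^nI/\m^{n+1}I)\otimes_kI_0 .
\]
The first factor is finite with trivial action, so $H^1(G,T_n/T_{n+1})=0$ by Lemma \ref{adjoint}.

The counit axioms give $\Delta'(g)\in(1+T_0)\Delta(g)$ for all $g\in G$. Suppose that we have found $J_n\in1+T_0$ with
\[
J_n^{-1}\Delta'(g)J_n=(1+c(g))\Delta(g),\qquad c(g)\in T_n,
\]
for all $g\in G$. Modulo $T_{n+1}$, the function $c$ is a continuous $1$-cocycle. So $c(g)\equiv t-g\cdot t$ for some $t\in T_n$, and $J_{n+1}=J_n(1+t)$ satisfies the same condition with $n+1$ in place of $n$. Starting from $J_0=1$ and passing to the limit, we obtain $J\in1+T_0$ with
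\begin{equation}\label{twist}
\Delta'(x)=J\Delta(x)J^{-1}\qquad\text{for all }x\in R.
\end{equation}

Let $J_{21}$ be the image of $J$ under the flip. Both coproducts are cocommutative, so $J_{21}$ also satisfies \eqref{twist}. By Lemma \ref{adjoint}, $J^{-1}J_{21}$ is a scalar, and applying $\varepsilon\otimes\varepsilon$ shows that it is $1$. The same argument in $R\wot R\wot R$, using coassociativity, gives
\[
(J\otimes1)\cdot(\Delta\otimes1)(J)=(1\otimes J)\cdot(1\otimes\Delta)(J).
\]
Therefore $\nabla(x):=J\Delta(x)$ is a coassociative, cocommutative coproduct on the $\cO$-module $R$, with counit $\varepsilon$. It satisfies
\begin{equation}\label{equivariant}
\nabla(hxg)=(h\otimes h)\nabla(x)(g\otimes g)\qquad\text{for }h\in H,\ g\in G .
\end{equation}

For each $U\trianglelefteq_oG$, the map $\nabla$ descends to $\cO[G/U]$. The dual of this coalgebra is a commutative $\cO$-algebra $E_U$, free of rank $|G/U|$, on which $G/U$ acts with ring of invariants $\cO$. The map
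\[
E_U\otimes E_U\to\prod_{g\in G/U}E_U,\qquad a\otimes b\mapsto(a\cdot g(b))_g
\]
is the transpose of $x\otimes g\mapsto J\Delta(x)(1\otimes g)$, and this is bijective. So $E_U$ is a Galois extension of $\cO$ with group $G/U$, in the sense of \cite{CHR}. In particular, it is finite \'etale.

Let $\cO^{nr}$ be the maximal unramified extension of $\cO$, meaning $\ol k$ in characteristic $p$. The $\cO^{nr}$-points of $E_U$ then form a $G/U$-torsor. They are the elements $u\in\cO^{nr}[G/U]$ with $\nabla(u)=u\otimes u$ and $\varepsilon(u)=1$, and they are units because $\cO^{nr}[G/U]$ is local. Taking the inverse limit over $U$ gives a right $G$-torsor $\mathcal{P}$ inside $\varprojlim\cO^{nr}[G/U]$.

Fix $u\in\mathcal{P}$. By \eqref{equivariant}, left multiplication by $H$ preserves $\mathcal{P}$, so $u^{-1}Hu\subseteq G$. This subgroup is closed, and its image spans $\cO^{nr}[G/U]$ for every $U$. Hence $u^{-1}Hu=G$.

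The Frobenius automorphism $\sigma$ of $\cO^{nr}$ over $\cO$ also preserves $\mathcal{P}$, so $\sigma(u)=uz$ for some $z\in G$. Since $\sigma$ fixes $H$ and $G$ pointwise, $z$ commutes with $u^{-1}Hu=G$. But \eqref{star} implies that $G$ has trivial centre. So $\sigma(u)=u$, which means that $u\in R$.
\end{proof}

\noindent\emph{Proof of Theorem \ref{B}.} Part (i) follows from Theorem \ref{A} and Proposition \ref{groups}.

For (ii), put $R=\cO G$ and $Q=Q(R)$. The automorphisms $g\mapsto\chi(g)\varphi(g)$ of $R$ define a homomorphism from $F:=\Hom(G,\cO^\times)\rtimes\Out(G)$ to the group of outer $\cO$-algebra automorphisms of $R$. It is surjective by Proposition \ref{groups}. The group $F$ is finite: $G$ has finite abelianisation, and $\Aut(G)$ is a compact subgroup of $\Aut(\g)$ in which the inner automorphisms form an open subgroup.

We claim that the normaliser of $R$ in $Q^\times$ is $K^\times R^\times$. Suppose first that $0\neq b\in R$ and $bR=Rb$. Conjugation by $b^{|F|}$ is an inner automorphism of $R$. So $b^{|F|}$ is a unit times a central element of $R$, and that element lies in $\cO$ by Lemma \ref{adjoint}. Since $R/\pi R$ is a domain, it follows that $b\in K^\times R^\times$.

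Now let $u\in Q^\times$ normalise $R$. Then $R\cap u^{-1}R$ is a reflexive $(R,R)$-lattice, so it equals $bR=Rb$ for some $b$ by Proposition \ref{principal}. Both $b$ and $ub$ lie in $R$ and normalise it, which proves the claim. Applying the claim to central elements of $Q$, and using Lemma \ref{adjoint}, shows that $Q$ has centre $K$.

By Theorem \ref{A}, every $\cO$-algebra automorphism of $Q$ preserves $R$ up to an inner automorphism. So it remains to show that if $g\mapsto\chi(g)\varphi(g)$ is inner on $Q$, then $\chi=1$ and $\varphi$ is inner on $G$. By the claim, there is $r\in R^\times$ with $rg=\chi(g)\varphi(g)r$ for all $g\in G$. Applying $\varepsilon$ gives $\chi=1$.

Thus $r$ is invariant under the action $x\mapsto\varphi(g)xg^{-1}$, and $\varepsilon(r)$ is a unit. For each open characteristic subgroup $U$ of $G$, the orbits of this action on $G/U$ have $p$-power size, so one of them is a single point. By compactness, there is a fixed point $x\in G$. Then $\varphi(g)=xgx^{-1}$ for all $g$.\qed

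\subsection{Nilpotent groups}

\noindent\emph{Proof of Corollary \ref{C}.} By Theorem \ref{A}, there is an isomorphism $KG\cong KH$. As in section 5.2, we may assume that it preserves the augmentations.

Since $G$ is nilpotent, the logarithm and the exponential identify the completion of $KG$ at its augmentation ideal with the corresponding completion $\widehat U$ of $U=U(\g\otimes K)$. The augmentation ideal of $U$ is polycentral, so it has the Artin--Rees property \cite[\S4.2]{MR}, and $\widehat U$ is flat over $U$. Hence there are quasi-isomorphisms of associative dg algebras
\[
\operatorname{RHom}_{\widehat U}(K,K)\simeq\operatorname{RHom}_U(K,K)\simeq C^*(\g\otimes K),
\]
where $C^*$ denotes the Chevalley--Eilenberg algebra. The same holds for $H$. So $C^*(\g\otimes K)$ and $C^*(\mathfrak{h}\otimes K)$ are quasi-isomorphic as associative dg algebras.

By a theorem of Campos, Petersen, Robert-Nicoud and Wierstra \cite[Theorem A]{CPRW}, two commutative dg algebras over a field of characteristic $0$ which are quasi-isomorphic as associative dg algebras are quasi-isomorphic as commutative dg algebras. The Chevalley--Eilenberg algebra of a nilpotent Lie algebra is a minimal Sullivan algebra, and quasi-isomorphic minimal Sullivan algebras are isomorphic. The differential in degree $1$ then gives $\g\otimes K\cong\mathfrak{h}\otimes K$.\qed

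\section{Congruence subgroups}

Let $\Gamma=\Gamma_n(N)$, with $n$ and $N$ as in Theorem \ref{D}, and take $\cO=\Z_p$. If $p^a$ is the exact power of $p$ dividing $N$ and $a\geq1$, let $G_p$ be the closure of $\Gamma$ in $SL_n(\Z_p)$. This is a uniform group, with $\Z_p$-Lie algebra $p^a\mathfrak{sl}_n(\Z_p)$. If $p\nmid N$, put $G_p=1$. We need three known facts.

\begin{itemize}
\item[(A1)] Every element of $SL_n(\Z)$ is a product of a bounded number of elementary matrices $x_{ij}(t)$ with $t\in\Z$ \cite{CK}.
\item[(A2)] The pro-$p$ completion of $\Gamma$ is $G_p$. This follows from the congruence subgroup property \cite{BMS}, because $SL_n(\Z_\ell)$ is perfect and $G_\ell$ is pro-$\ell$ for each prime $\ell$.
\item[(A3)] If $p\mid N$, then $\cD(\Gamma)$ is isomorphic to the skew subfield of $Q(\Z_pG_p)$ generated by $\Gamma$.
\end{itemize}

To see (A3), take a matrix over $\Z\Gamma$, and consider the normalised ranks of its images over the group algebras of the quotients of $\Gamma$ by its congruence subgroups of level $Np^i$. These converge to its von Neumann rank by \cite{Lueck}, and to its rank over $Q(\Z_pG_p)$ by Harris' theorem \cite[\S2]{BLLS}. So the same matrices over $\Z\Gamma$ become invertible in the two skew fields. This determines a skew field generated by $\Z\Gamma$ up to isomorphism \cite[Chapter 4]{Cohn}.

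\subsection{Bounding the height}

Let $H$ be a $p$-valuable group, $\Lambda=\Z_pH$ and $Q=Q(\Lambda)$. The group $\Gamma$ is not compact, so we need a replacement for Baire's theorem. For $x\in Q^\times$, define
\[
s(x):=\min\{\delta(L,xL):L\text{ a lattice}\}\leq\hgt(x).
\]
This is an analogue of the scale function of Willis \cite{Willis}.

\begin{lemma}\label{scale}
For all $x\in Q^\times$, we have $s(x^2)\geq2s(x)$.
\end{lemma}

\begin{proof}
Let $X$ be a lattice, and put $Y=xX$ and $W=x^2X$. Then
\begin{align*}
s(x)&\leq\delta(X+Y,\,Y+W)=e\big(W/(W\cap(X+Y))\big),\\
s(x)&\leq\delta(X\cap Y,\,Y\cap W)=e\big((Y\cap W)/(X\cap Y\cap W)\big)\leq e\big((W\cap(X+Y))/(W\cap X)\big).
\end{align*}
Adding these gives $2s(x)\leq e(W/(W\cap X))=\delta(X,x^2X)$.
\end{proof}

\begin{proposition}\label{extend}
Let $\alpha:\Gamma\to Q^\times$ be any homomorphism. Then there is a character $\chi:\Gamma\to\mu_{p-1}\subseteq\Z_p^\times$ such that $\chi^{-1}\alpha$ extends to a $\Z_p$-algebra homomorphism $\Z_pG_p\to Q$.
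\end{proposition}

\begin{proof}
Let $z$ be a conjugate in $SL_n(\Z)$ of some $x_{ij}(N^2)$. For distinct $i,j,l$ we have
\[
[x_{il}(Nt),x_{lj}(Nt)]=x_{ij}(N^2)^{t^2}.
\]
So there are $y_1,y_2\in\Gamma$ with $z^{t^2}=[y_1^t,y_2^t]$ for all $t\geq1$. By \eqref{height}, $\hgt(\alpha(z)^{t^2})\leq Ct$ for some constant $C$. Lemma \ref{scale} then gives
\[
4^r\,s(\alpha(z))\leq s\big(\alpha(z)^{4^r}\big)\leq2^rC\qquad\text{for all }r,
\]
and so $s(\alpha(z))=0$.

Thus $\alpha(z)\ol L\subseteq\ol L$ for some lattice $L$. Since $z$ is a commutator in $\Gamma$, the element $\alpha(z)$ preserves degrees, and therefore $\alpha(z)\ol L=\ol L$. It follows that the height is at most $\delta(\Lambda,\ol L)+\delta(\ol L,\Lambda)$ on the group generated by $\alpha(z)$.

Now write $\gamma\in\Gamma$ as in (A1). Split each factor as $x_{ij}(N^2)^qx_{ij}(t_0)$ with $0\leq t_0<N^2$, and move the terms $x_{ij}(t_0)$ to the right. We obtain $\gamma=z_1^{q_1}\cdots z_r^{q_r}f$, where each $z_i$ is a conjugate as above, $f\in\Gamma$, and the tuple $(z_1,\dots,z_r,f)$ lies in a finite set independent of $\gamma$. So the height is bounded on $\alpha(\Gamma)$. By Proposition \ref{fixed}, $\alpha(\Gamma)$ stabilises a lattice $L$.

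Let $E=\{x\in Q:xL\subseteq L\}$. This is a closed $\Z_p$-subalgebra of $Q$. It lies in the compact set $Ll^{-1}$ for any non-zero $l\in L$, so it is compact. By Lemma \ref{order}(i), we have $v\geq0$ on $E$, and the ideal $E_1=\{x\in E:v(x)>0\}$ satisfies $E/E_1=\F_p$. Hence $E$ is a profinite ring, the group $1+E_1$ is pro-$p$, and $E^\times=\mu_{p-1}\times(1+E_1)$.

Let $\chi$ be the first component of $\alpha$. By (A2), $\chi^{-1}\alpha$ extends to a continuous homomorphism $G_p\to1+E_1$, and hence to $\Z_pG_p\to E$.
\end{proof}

\subsection{Recovering the level}

\noindent\emph{Proof of Theorem \ref{D}.} Put $\Gamma=\Gamma_n(N)$ and $\Gamma'=\Gamma_m(N')$, and let $\theta:\cD(\Gamma)\to\cD(\Gamma')$ be an isomorphism. Let $p$ be a prime dividing $N'$, and put $B=\Z_pG'_p$, where $G'_p$ is the closure of $\Gamma'$ in $SL_m(\Z_p)$. By (A3), we may regard $\cD(\Gamma')$ as a subring of $Q(B)$.

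Proposition \ref{extend} gives a $\Z_p$-algebra homomorphism $\rho:A=\Z_pG_p\to Q(B)$ whose image contains $\theta(\Gamma)$. This image is a Noetherian domain, and its skew field of fractions $Q_1\subseteq Q(B)$ contains $\theta(\cD(\Gamma))$, and hence $\Gamma'$. In particular, $Q_1$ is not commutative, so $G_p\neq1$ and $p\mid N$. The rings $A$ and $B$ have dimensions $n^2$ and $m^2$.

Let $S$ be the graded domain spanned by the symbols of the elements of $\rho(A)$, for the valuation $v$ on $Q(B)$. The subring $\Z\Gamma'$ is dense in $B$ and lies in $Q_1$, so the field of fractions of $S$ contains $\gr B$. Hence $S$ contains $m^2$ algebraically independent homogeneous elements, necessarily of positive degree. Counting monomials in them, we find that the quotient of $\rho(A)$ by $\{x:v(x)\geq t\}$ has length at least $ct^{m^2}$ for large $t$, with $c>0$. By Lemma \ref{continuity}, this quotient is killed by $\m_A^t$. So (P2) gives
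\[
n^2=d(A)\geq d(\rho(A))\geq m^2 .
\]
By symmetry, $n=m$, and $N$ and $N'$ have the same prime divisors. Moreover $d(\rho(A))=d(A)$, so $\rho$ is injective. It therefore extends to an isomorphism $\rho:Q(A)\to Q_1$.

We next show that $Q_1=Q(B)$. Apply Proposition \ref{extend} to the restriction of $\rho^{-1}$ to $\Gamma'$. This gives a character $\chi':\Gamma'\to\mu_{p-1}$ and a homomorphism $\rho':B\to Q(A)$ with $\rho\rho'(\gamma)=\chi'(\gamma)^{-1}\gamma$ for all $\gamma\in\Gamma'$. By Lemma \ref{continuity}, the map $\rho\rho':B\to Q(B)$ is continuous and $v(\rho\rho'(\gamma)-1)>0$. So $\chi'=1$, and $\rho\rho'$ is the inclusion of $B$. Thus $B\subseteq Q_1$, as required.

We have shown that $Q(\Z_pG_p)\cong Q(\Z_pG'_p)$, and so $G_p\cong G'_p$ by Theorem \ref{B}. Let $p^a$ and $p^b$ be the exact powers of $p$ dividing $N$ and $N'$. Then the $\Z_p$-Lie algebras $p^a\mathfrak{sl}_n(\Z_p)$ and $p^b\mathfrak{sl}_n(\Z_p)$ are isomorphic. Since $\mathfrak{sl}_n(\Z_p)$ is perfect for $n\geq3$, their abelianisations have exponents $p^a$ and $p^b$. So $a=b$ for every prime $p$ dividing $N'$, and $N=N'$.\qed

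\end{document}
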